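\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{coro}[propo]{Corollary}
\newtheorem{thm}[propo]{Theorem}

\def\reals{{\mathbb R}}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\eps{\varepsilon}
\def\sT{{\sf T}}
\def\normal{{\sf N}}
\def\id{{\rm I}}
\def\tr{{\rm tr}\,}
\def\de{{\rm d}}
\def\dist{{\rm dist}}
\def\KL{{\rm KL}}
\def\Err{{\rm Err}}
\def\cI{{\cal I}}
\def\cS{{\cal S}}
\def\cP{{\cal P}}
\def\cQ{{\cal Q}}
\def\cN{{\cal N}}
\def\oR{\overline{R}}
\def\<{\langle}
\def\>{\rangle}

\title{The Optimal Sample Size in Hypothesis Testing\\ for Sparse Regression Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study hypothesis testing in regression models that depend on $p$ Gaussian covariates through a few $s$-sparse linear indices. The model may be linear, generalized linear, or have an unknown link, and the covariance is unknown. Existing minimax results for testing a parameter in the presence of such a nuisance treat one model at a time and leave constants undetermined.

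We give one formula for all these problems. When $s=p^{o(1)}$, the optimal sample size for testing two hypotheses is $(1+o(1))(s\log p)/R_*$. Here $R_*$ is the least information that a Gaussian measurement error in the index must carry about the response to make the hypotheses coincide. It is computed from a single observation in fixed dimension. The same construction gives the limiting minimax length of confidence intervals, and covers shrinking alternatives in regular parametric models.

In particular, we trace the familiar requirement $n\gtrsim(s\log p)^2$ for root-$n$ inference to a heat equation satisfied by the likelihood. If no such equation holds, then $n\ge Cs\log p$ suffices. For linear and logistic regression with jointly Gaussian covariates it does hold, and beyond square-root sparsity the detection boundary for a coefficient is asymptotically $2s\log p/\sqrt n$ standard errors.
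\end{abstract}

\section{Introduction}

Suppose that we observe $n$ independent copies $(V_1,Z_1),\dots,(V_n,Z_n)$ of a pair drawn according to
\begin{equation}\label{eq:model}
Z\sim\normal(0,\Sigma)\,,\qquad V\,|\,Z\sim k_\psi(\,\cdot\,|\,B^\sT Z)\,.
\end{equation}
The vector $Z\in\reals^p$ contains control covariates, and $V$ contains the few variables under study. The controls act through the \emph{index} $G=B^\sT Z\in\reals^r$, where $r$ is fixed and $B\in\reals^{p\times r}$ has at most $s$ non-zero rows. The family of densities $k$ is given, while $\psi$, $B$ and $\Sigma$ are unknown. We want to test hypotheses about $\psi$ and about the signal covariance $\Lambda=B^\sT\Sigma B$.

The basic example is the linear model $Y=\<\theta_0,X\>+W$, with $X\sim\normal(0,\Omega^{-1})$ and Gaussian noise. To test $\theta_{0,i}=0$, take $V=(X_i,Y)$, let $Z$ be the other coordinates of $X$, and let $G=\E[V|Z]$. Then $\psi$ consists of $\theta_{0,i}$ and two noise levels, and $s$ counts the controls on which $\theta_0$ or the $i$-th row of $\Omega$ is non-zero. Other choices of $k$ give logistic regression, treatment models, multivariate regression and multi-index models with unknown link.

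\subsection{Main idea and summary of contributions}

In the linear model, the debiased Lasso \cite{ZZ14,GBRD14} detects a coefficient of order $n^{-1/2}$ when $n\gg(s\log p)^2$, although estimating $\theta_0$ only takes order $s\log p$ samples. Javanmard and Montanari \cite{JM13} asked whether optimal tests exist at the latter sample size. They obtained nearly optimal power on average over coordinates for $n\gg s(\log p)^2$, given a good estimate of $\Omega$. For known $\Omega$, individual coordinates were later handled in \cite{JM18,BZ22}. For unknown $\Omega$ the answer is negative: the minimax separation has order $n^{-1/2}+(s\log p)/n$ when $s$ is below a small power of $p$ \cite{CG17}; see also \cite{RSZZ15,BFZ22}. Other linear functionals are studied in \cite{XH26}, and binary outcomes in \cite{CGM23}.

Other models behave differently. If the tested covariate has a non-Gaussian residual, higher-order orthogonal moments tolerate much larger $s$ \cite{MSZ18,JMS25}, and such moments can be built in many likelihood models \cite{BJW24}. Lower bounds for black-box nuisance estimators are known for particular functionals \cite{BKW23,JMS25,GYCF26}. These results leave the general problem open:
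\begin{quote}
\emph{Given a sparse regression model and two hypotheses, how many samples are needed to tell them apart?}
\end{quote}

Our answer rests on the following observation. Given a few linear functions of $Z$, the index splits into an observed part and an independent Gaussian error. This is a measurement error model of Berkson type \cite{Ber50}. We prove that, from $n$ samples, one can choose a bounded number of linear functions so that the error carries at most $(1+o(1))(s\log p)/n$ nats about $V$. Conversely, an error that carries less can be spread over $s$ random covariates, and then no procedure can tell it from fresh noise. The two bounds have the same constant, and they lead to the following results.
\begin{description}
\item[Optimal sample size.] For any two fixed hypotheses, the minimax error jumps from one to zero at $n=(s\log p)/R_*$, with $R_*$ given by Eq.~\eqref{eq:Rstar}. We only assume that $k$ is smooth and that $\psi$ lies in a compact metric space. We also obtain the limiting minimax length of confidence intervals for any continuous functional of $(\psi,\Lambda)$.
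\item[Root-$n$ testing.] In regular parametric models the characterization extends to shrinking alternatives. If the likelihood satisfies a heat equation that moves the tested parameter, root-$n$ testing is possible for $s\log p=O(\sqrt n)$ and impossible for $s\log p\gg\sqrt n$. If it satisfies no heat equation, root-$n$ testing is possible for $s\log p\le cn$.
\item[Generalized linear models.] For a Gaussian covariate of interest, we find the detection boundary beyond square-root sparsity with its sharp constant. For a binary covariate of interest, root-$n$ tests exist at the sample size asked for in \cite{JM13}.
\end{description}

These results have limits. The controls must be Gaussian. The sharp constants require $\log(ns)=o(\log p)$; when $p$ is a sufficiently large power of $s$ and $p\ge n$, the bounds match up to a constant factor in $s\log p$. Our tests enumerate supports and do not run in polynomial time. We locate the threshold but do not compute the power at the threshold.

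Several tools in the proofs are borrowed. Hiding a confounder on random coordinates is the device of \cite{RSZZ15,CG17}. We analyze it by Wyner's soft covering argument \cite{Wyn75}, with unequal coefficients as in sparse superposition codes \cite{JB14}. The upper bound uses progressive mixtures \cite{YB99}, tempered posteriors \cite{Zha06} and Maurey's sampling argument \cite{Pis81}. Sharp mutual information thresholds are known for recovering or detecting the sparse signal itself \cite{SC17,RXZ19}, and our formula is analogous to the modulus of continuity of \cite{DL91}.

\subsection{Definitions and notations}

We write $\|\cdot\|$ and $\<\cdot,\cdot\>$ for the Euclidean norm and scalar product, also for matrices. The Hellinger distance is defined by $h(f,g)^2=\int(\sqrt f-\sqrt g)^2$. It bounds total variation, and $h^2\le\KL$. Logarithms are natural.

The parameter $\psi$ lies in a compact metric space $(\Psi,\dist)$. Each $k_\psi(\cdot|u)$ is a strictly positive density with respect to a $\sigma$-finite measure $\nu$, and $k$ is jointly measurable. Fix $K>1$. A \emph{hypothesis} is a non-empty subset $\Theta$ of
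\[
\Theta_{\rm all}\equiv\Psi\times\{\Lambda:\ 0\preceq\Lambda\preceq K\id\}\,.
\]
We let $\cP(\Theta)$ be the set of laws \eqref{eq:model} with $(\psi,B^\sT\Sigma B)\in\Theta$, with $K^{-1}\id\preceq\Sigma\preceq K\id$, and with at most $s$ non-zero rows in $B$. The minimax error is
\[
\Err_n(\Theta_0,\Theta_1)\equiv\inf_\phi\Big\{\sup_{P\in\cP(\Theta_0)}P^{\otimes n}(\phi=1)+\sup_{P\in\cP(\Theta_1)}P^{\otimes n}(\phi=0)\Big\}\,,
\]
where $\phi$ ranges over randomized tests. Throughout, $n,s\to\infty$, $p\ge\max(n,s)$, and
\[
R_n\equiv(s\log p)/n\,.
\]
Constants $c,C>0$ do not depend on $n,p,s$ or on the unknown parameters.

For $x=(\psi,u)$ we write $k_x=k_\psi(\cdot|u)$ and $|x-x'|^2=\dist(\psi,\psi')^2+\|u-u'\|^2$.
\begin{description}
\item[{\sc Assumption 1.}] There are $\rho_0\in(0,1]$ and $C_0$ such that $\int k_x^{1+\rho_0}k_{x'}^{-\rho_0}\de\nu\le\exp(C_0|x-x'|^2)$ for all $x,x'$.
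\item[{\sc Assumption 2.}] $\Psi$ is a subset of $\reals^d$ with the Euclidean metric, and $h(k_x,k_{x'})\ge c|x-x'|$ whenever $\|u\|,\|u'\|\le1$.
\end{description}
Assumption 1 is a Lipschitz condition in R\'enyi divergence. It holds for linear and logistic models (Appendix~\ref{app:glm}). It also holds for $V=\psi(G)+W$ with Gaussian noise, when $\psi$ is an unknown bounded $1$-Lipschitz function of $G$ clipped to a fixed cube and $\dist$ is the uniform distance. We use two settings. The \emph{general setting} means Assumption 1 and $\liminf R_n>0$. The \emph{regular setting} means Assumptions 1 and 2, with no condition on $R_n$.

\section{Reduction to a measurement error model}

A \emph{shadow} is a triple $\omega=(\psi,A,\Gamma)$ with $A\in\reals^{r\times2r}$ and $\Gamma\succeq0$, such that $\Lambda(\omega)\equiv AA^\sT+\Gamma\preceq K\id$. It describes the model
\begin{equation}\label{eq:shadow}
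G=A\zeta+\Delta\,,\qquad V\,|\,(\zeta,\Delta)\sim k_\psi(\cdot|G)\,,
\end{equation}
where $\zeta\sim\normal(0,\id_{2r})$ and $\Delta\sim\normal(0,\Gamma)$ are independent and only $(V,\zeta)$ is observed. Let $Q_\omega$ be the law of $(V,\zeta)$. Given $\zeta$, the density of $V$ is $k_{\psi,\Gamma}(\cdot|A\zeta)$, where $k_{\psi,\Gamma}(v|u)\equiv\E\,k_\psi(v|u+\Delta)$. The \emph{hidden information} of the shadow is the conditional mutual information
\[
\cI(\omega)\equiv I(V;\Delta\,|\,\zeta)=\E\log\frac{k_\psi(V|G)}{k_{\psi,\Gamma}(V|A\zeta)}\,.
\]
Let $\cS(\Theta,R)$ be the set of shadows with $(\psi,\Lambda(\omega))\in\Theta$ and $\cI(\omega)\le R$. For two hypotheses, define the non-increasing function
\begin{equation}\label{eq:D}
D(R)\equiv\inf\big\{h(Q_{\omega_0},Q_{\omega_1}):\ \omega_0\in\cS(\Theta_0,R),\ \omega_1\in\cS(\Theta_1,R)\big\}\,.
\end{equation}

We also allow $\zeta$ to have any fixed larger dimension. This does not change $D$. Indeed, the quantities $\cI(\omega)$, $h(Q_\omega,Q_{\omega'})$ and $\|A-A'\|$ depend on $A,A'$ only through the joint law of $(A\zeta,A'\zeta)$, which can be realized in dimension $2r$.

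Shadows arise from model \eqref{eq:model} as follows. Let $O$ be a matrix with $p$ rows and orthonormal columns, and set $\zeta=(O^\sT\Sigma O)^{-1/2}O^\sT Z$. Then $\E[G|\zeta]=A\zeta$ for some $A$, and $G-A\zeta$ is Gaussian and independent of $\zeta$. Hence $(V,\zeta)\sim Q_\omega$ for a shadow with the true values of $\psi$ and $\Lambda$, and $\cI(\omega)=I(V;Z\,|\,O^\sT Z)$.

Table~\ref{tab:alg} chooses $O$ from the data. In the regular setting we take $\delta_n=1/n$. In the general setting we let $\delta_n\to0$ so slowly that the net of $\Psi$ has $e^{o(n)}$ points.

\begin{table}[t]
\caption{Selection of a bounded number of linear functions of the controls}\label{tab:alg}
\hrule\medskip
{\bf Input:} observations $(V_i,Z_i)_{i\le n}$, sparsity $s$, exponent $\eta\in(1/2,1)$, integer $m\ge2$.
\begin{enumerate}
\item List all pairs $(\psi_j,B_j)$, $j\in\cN$, of the following kind. The point $\psi_j$ belongs to a minimal $\delta_n$-net of $\Psi$. For some set of $s$ rows, $B_j$ belongs to a minimal $(1/n)$-net of the matrices supported on these rows with $\|B\|\le\sqrt rK$.
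\item For $i\le n$, form the probability vector $w_i(j)\propto\prod_{l<i}k_{\psi_j}(V_l|B_j^\sT Z_l)^\eta$. Set $\bar w=n^{-1}\sum_iw_i$.
\item Draw $j_1,\dots,j_m$ independently from $\bar w$.
\end{enumerate}
{\bf Output:} $O\in\reals^{p\times mr}$ with orthonormal columns whose span contains the columns of $B_{j_1},\dots,B_{j_m}$.
\medskip\hrule
\end{table}

\begin{propo}\label{pro:learn}
In either setting, let $\oR_n\equiv s(\log p+C_1\log n)/n$ for a suitable constant $C_1$. For any $\eps,\alpha\in(0,1)$ there are $\eta,m$ such that, for all large $n$ and every law in $\cP(\Theta_{\rm all})$, the output of Table~\ref{tab:alg} satisfies
\[
I(V;Z\,|\,O^\sT Z)\le(1+\eps)\oR_n
\]
with probability at least $1-\alpha$. Here $(V,Z)$ is a new observation and $O$ is held fixed.
\end{propo}

For the converse, let $\widetilde Q_\omega$ be the law of $(V,Z)$ under which $V$ and the first $2r$ coordinates of $Z$ follow $Q_\omega$, while the other coordinates are independent standard normals.

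\begin{propo}\label{pro:hide}
In either setting, for any $\eps\in(0,1)$ there is $\gamma>0$ such that the following holds for $s\le p^\gamma$ and all large $n$. For every shadow $\omega$ with $\cI(\omega)\le(1-\eps)R_n$, there is a random matrix $B$ with at most $s$ non-zero rows and $B^\sT B=\Lambda(\omega)$ with this property: the law of $n$ observations from \eqref{eq:model} with parameters $\psi$, $B$, $\Sigma=\id$, averaged over $B$, is within total variation $4p^{-\gamma}$ of $\widetilde Q_\omega^{\otimes n}$.
\end{propo}
The two propositions are proved in Sections~\ref{proof:learn} and~\ref{proof:hide}.

\section{The optimal sample size}

For two fixed hypotheses, define
\begin{equation}\label{eq:Rstar}
R_*\equiv\inf\{R\ge0:\ D(R)=0\}\in[0,\infty]\,.
\end{equation}

\begin{thm}\label{thm:main}
Let Assumption 1 hold, let $s=p^{o(1)}$, and let $(s\log p)/n\to R\in(0,\infty)$. Then
\[
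\lim_{n\to\infty}\Err_n(\Theta_0,\Theta_1)=\begin{cases}0&\text{if }R<R_*\,,\\1&\text{if }R>R_*\,.\end{cases}
\]
The second conclusion holds even if it is known that $\Sigma=\id$.
\end{thm}

Thus the threshold is the same whether or not the covariance of the controls is known. Note that the dependence of the tested covariate on the controls is part of $B$, and remains unknown in both cases.

To illustrate the formula, let $V=G+W$ with $W\sim\normal(0,N)$, and test $N=N_0$ against $N=N_1$, with $K$ large. Two shadows have the same law exactly when they share $A$ and $S=N+\Gamma$, and $\cI=\frac12\log(\det S/\det N)$. We must therefore minimize $\det S$ subject to $S\succeq N_0,N_1$. Choose coordinates in which $N_0=\id$ and $N_1={\rm diag}(\lambda_1,\dots,\lambda_r)$. Hadamard's inequality for $S^{-1}$ shows that the minimum is $\prod_i\max(1,\lambda_i)$. Hence
\[
R_*=\frac12\max\Big\{\sum_i(\log\lambda_i)_+\,,\ \sum_i(\log\lambda_i)_-\Big\}\,.
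\]
For $r=1$ this agrees with the threshold of \cite{RXZ19}.

We turn to confidence intervals. Let $\Theta$ be compact and $g:\Theta\to\reals$ continuous. Write $g(\omega)=g(\psi,\Lambda(\omega))$ and
\[
W(R)\equiv\sup\big\{|g(\omega)-g(\omega')|:\ \omega,\omega'\in\cS(\Theta,R),\ Q_\omega=Q_{\omega'}\big\}\,.
\]

\begin{coro}\label{cor:ci}
Under the conditions of Theorem~\ref{thm:main}, suppose that the monotone function $W$ is continuous at $R$. If $w>W(R)$, there are intervals of length $w$ whose coverage of $g$ tends to one uniformly on $\cP(\Theta)$. If $w<W(R)$, the worst-case coverage of any interval of length $w$ is at most $1/2+o(1)$.
\end{coro}

\subsection{Shrinking alternatives}

In the regular setting, the function \eqref{eq:D} also decides between hypotheses that depend on $n$.

\begin{thm}\label{thm:local}
Let Assumptions 1 and 2 hold, let $\log(ns)=o(\log p)$, and fix $\eps\in(0,1)$. Let $\Theta_0,\Theta_1$ be arbitrary sequences of hypotheses.
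\begin{enumerate}
\item[(a)] If $n\,D((1+\eps)R_n)^2/\log n\to\infty$, then $\Err_n\to0$.
\item[(b)] If $n\,D((1-\eps)R_n)^2\to0$, then $\Err_n\to1$.
\end{enumerate}
If we only assume $s\le p^\gamma$ for a small $\gamma=\gamma(\eps)$, then (b) still holds, and (a) holds with $1+\eps$ replaced by a constant.
\end{thm}
The results of this section are proved in Section~\ref{proof:main}. The factor $\log n$ in (a) is absent from the applications below.

\section{Root-$n$ testing and the heat equation}\label{sec:heat}

We now ask when one coordinate of $\psi$ can be tested at the parametric rate.
\begin{description}
\item[{\sc Assumption 3.}] $\Psi\subset\reals^d$ is convex with non-empty interior. For each $v$, the function $k$ and the derivatives $\nabla_\psi k$, $\nabla_uk$, $\nabla_u^2k$ are continuous in $(\psi,u)$ and bounded by $C_ve^{C_v\|u\|}$. For each of these derivatives $\partial k$, the map $x\mapsto\partial k_x/\sqrt{k_x}$ is bounded and continuous in $L^2(\nu)$.
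\end{description}
Let $\Theta_+\equiv\Psi\times\{\Lambda:K^{-1}\id\preceq\Lambda\preceq K\id\}$. We write $\Err_n(\mu)$ for the minimax error of testing $\psi_1=0$ against $|\psi_1|\ge\mu$ within $\Theta_+$. We say that \emph{root-$n$ testing is possible} if $\Err_n(\mu_n)\to0$ whenever $\sqrt n\mu_n\to\infty$. By Assumption 1, no smaller separation is possible even when $B$ is known.

Let $t\in\reals^d$ and $M,H\in\reals^{r\times r}$, with $H$ symmetric. We call $(t,M,H)$ a \emph{solution at $\psi$} if
\begin{equation}\label{eq:heat}
\<t,\nabla_\psi k\>+\<Mu,\nabla_uk\>+\tfrac12\<H,\nabla_u^2k\>=0\qquad\text{for almost every }(v,u)\,.
\end{equation}
This is a heat equation with linear drift. It says that, to first order, a change in $\psi$ is cancelled by a linear change of the index and a change in its Gaussian blur.

\begin{thm}\label{thm:heat}
Let Assumptions 1, 2 and 3 hold. There are constants $c,\gamma>0$ such that:
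\begin{enumerate}
\item[(a)] $\Err_n(\mu_n)\to0$ if $\mu_n\gg n^{-1/2}+R_n$. Thus root-$n$ testing is possible for $s\log p=O(\sqrt n)$.
\item[(b)] If Eq.~\eqref{eq:heat} has no non-zero solution at any $\psi\in\Psi$, then root-$n$ testing is possible for $s\log p\le cn$.
\item[(c)] Suppose that Eq.~\eqref{eq:heat} has a solution with $t_1\neq0$ at an interior point $\psi$ with $\psi_1=0$. If $s\log p\gg\sqrt n$ and $s\le p^\gamma$, then $\Err_n(C/\sqrt n)\to1$ for every $C$. Hence root-$n$ testing is impossible.
\end{enumerate}
\end{thm}
The proof is in Section~\ref{proof:heat}. Equation~\eqref{eq:heat} is a linear dependence among finitely many known functions, so it can be checked by hand. Models that fall under neither (b) nor (c) are still covered by (a) and by Theorem~\ref{thm:local}.

\section{Generalized linear models}\label{sec:glm}

Let $V=(T,Y)$, where $T$ is the covariate of interest. Given $(T,Z)$, let $Y$ have density $f(y|\vartheta)=\exp(y\vartheta-\varphi(\vartheta))$. We assume that $\varphi$ is finite on $\reals$, that $\varphi''>0$, and that $\varphi''$ and $\varphi''''$ are bounded. This includes logistic regression, and linear regression with known variance.

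First let all covariates be jointly Gaussian:
\begin{equation}\label{eq:gauss}
T\,|\,Z\sim\normal(G_1,\tau^2)\,,\qquad\vartheta=\beta(T-G_1)+G_2\,,\qquad\psi=(\beta,\tau)\in[-1,1]\times[\tau_0,\tau_1]\,,
\end{equation}
with $0<\tau_0<\tau_1$. Thus $\beta$ is the coefficient of $T$, and $1/\tau^2$ is the corresponding diagonal entry of the precision matrix. If $B$ were known, the efficient standard error at $\beta=0$ would be $(n\tau^2\E\varphi''(G_2))^{-1/2}$. Its largest value over the null hypothesis is $(n\kappa)^{-1/2}$, where
\[
\kappa\equiv\tau_0^2\min_{1/K\le\lambda\le K}\E\,\varphi''(\sqrt\lambda\,\xi)\,,\qquad\xi\sim\normal(0,1)\,.
\]

\begin{thm}\label{thm:glm}
In model \eqref{eq:gauss}, let $\sqrt n\ll s\log p\ll n$ and $\log n=o(\log p)$. Set
\[
\mu_n^*\equiv\frac{2s\log p}{\sqrt n}\cdot\frac1{\sqrt{n\kappa}}\,.
\]
Then $\Err_n((1+\eps)\mu_n^*)\to0$ and $\Err_n((1-\eps)\mu_n^*)\to1$ for every $\eps\in(0,1)$.
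\end{thm}
Measured in standard errors, the boundary is the same for all these outcome families.

Next let the covariate of interest be binary. With $\pi(u)=1/(1+e^{-u})$,
\begin{equation}\label{eq:binary}
\prob(T=1|Z)=\pi(G_1)\,,\qquad\vartheta=\beta T+G_2\,,\qquad\psi=\beta\in[-1,1]\,.
\end{equation}

\begin{coro}\label{cor:glm}
In model \eqref{eq:gauss}, root-$n$ testing is possible for $s\log p=O(\sqrt n)$, and impossible for $s\log p\gg\sqrt n$, $s\le p^\gamma$. In model \eqref{eq:binary} with linear or logistic outcome, it is possible for $s\log p\le cn$.
\end{coro}
The second statement uses the curvature of $\pi$, as selection models do \cite{Hec79}. It relies on Gaussian controls and on the lower bound for $\Lambda$ in $\Theta_+$. It therefore does not conflict with the lower bound for binary treatments and arbitrary nuisance functions in \cite{JMS25}.

\section{Proofs}

We use Lemmas~\ref{lem:dist}, \ref{lem:renyi} and~\ref{lem:elem} from Appendix~\ref{app:aux}. For $\rho>0$, let $g_\rho(x)\equiv x^{1+\rho}-1-(1+\rho)(x-1)\ge0$.

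\subsection{Proof of Proposition~\ref{pro:learn}}\label{proof:learn}

Let $(\psi,B)$ be the true parameters, and note that $\|B\|^2\le K\tr\Lambda\le rK^2$. Write $k_*=k_\psi(v|B^\sT z)$, and for $j\in\cN$ let
\[
L_j(v,z)=k_{\psi_j}(v|B_j^\sT z)/k_*\,,\qquad{\sf d}_j^2=\dist(\psi_j,\psi)^2+\E\|(B_j-B)^\sT Z\|^2\le C\,.
\]
The symbol $\E$ integrates over a new observation $(V,Z)$, so $\E L_j=1$. Fix $\eta\in(1/2,1)$ and a small $a>0$, and put $b=a\eta$. For $L\ge0$ with $\E L=1$, define
\[
F(L)\equiv(1-\E L^b)/b=\E f_b(L)\,,\qquad f_b(x)\equiv x-1-(x^b-1)/b\,.
\]

\emph{Step 1: the mixture predicts well.} There are at most $p^s$ supports, and each net of matrices has at most $(Cn)^{rs}$ points. Hence $\log|\cN|\le(1+o(1))n\oR_n$ for a suitable $C_1$. Let $j_*$ be a net point within $\delta_n$ of $\psi$ and within $1/n$ of $B$. Assumption 1 gives $\E L_{j_*}^{-\rho_0}\le\exp(C\delta_n^2+Cn^{-2})$. By Markov's inequality, with probability at least $1-1/n$,
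\[
\sum_i\log L_{j_*}(V_i,Z_i)\ge-C(n\delta_n^2+\log n)=-o(n\oR_n)\,.
\]
Let $X_i=\sum_jw_i(j)L_j(V_i,Z_i)^\eta$. The product of the $X_i$ telescopes, and on the above event
\[
\prod_{i\le n}X_i=\frac1{|\cN|}\sum_j\prod_{i\le n}L_j(V_i,Z_i)^\eta\ge\exp\{-(1+o(1))n\oR_n\}\,.
\]
Let $\E_{i-1}$ denote expectation given the first $i-1$ observations. For $q\in\{a,1\}$, the product $\prod_iX_i^q/\E_{i-1}X_i^q$ has mean one, so it exceeds $n$ with probability at most $1/n$. Taking logarithms and using $1-y\le-\log y$, we get with probability at least $1-3/n$
\begin{equation}\label{eq:regret}
\frac1n\sum_{i\le n}\big(1-\E_{i-1}X_i^q\big)\le(1+o(1))\,q\oR_n\,,\qquad q\in\{a,1\}\,.
\end{equation}
We work on this event from now on.

Let $\bar L=\sum_j\bar w(j)L_j$. By concavity, $X_i^a\le(\sum_jw_i(j)L_j)^b$. Using concavity again for the average over $i$, the case $q=a$ yields
\begin{equation}\label{eq:Fbar}
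F(\bar L)\le(1+o(1))\,\oR_n/\eta\,.
\end{equation}
The case $q=1$ reads $\sum_j\bar w(j)(1-\E L_j^\eta)\le(1+o(1))\oR_n$. Since $\eta x+1-\eta-x^\eta\ge c_\eta(\sqrt x-1)^2$, Lemma~\ref{lem:dist}(c) gives
\begin{equation}\label{eq:spread}
\sum_j\bar w(j)\,{\sf d}_j^2\le C_\eta\oR_n\,.
\end{equation}

\emph{Step 2: a bounded number of draws suffices.} Let $\hat L=m^{-1}\sum_{l\le m}L_{j_l}$ and $\lambda\ge2$. Apply Lemma~\ref{lem:elem}(a) at each $(v,z)$ and integrate. With Lemma~\ref{lem:dist}(a), this gives
\begin{equation}\label{eq:sample}
\E_{j_1,\dots,j_m}\E\big(\hat L^{1/2}-\bar L^{1/2}\big)^2\le\sum_j\bar w(j)\Big\{\frac{C\lambda}m{\sf d}_j^2+2\E(L_j-\lambda)_+\Big\}\,.
\end{equation}
To bound the last term, note that $(x-\lambda)_+\le C\lambda^{-\rho_0}g_{\rho_0}(x)$. Let $t=|(\psi_j,B_j^\sT Z)-(\psi,B^\sT Z)|$. By Assumption 1, for any $t_0>0$,
\[
\E[(L_j-\lambda)_+|Z]\le\min\big\{1,\,C\lambda^{-\rho_0}(e^{C_0t^2}-1)\big\}\le C\lambda^{-\rho_0}e^{C_0t_0^2}\,t^2+t^4/t_0^4\,.
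\]
We have $\E t^2={\sf d}_j^2$ and $\E t^4\le3{\sf d}_j^4\le C{\sf d}_j^2$. Choose $t_0$ large, then $\lambda$, then $m$. By Eq.~\eqref{eq:spread}, the right side of Eq.~\eqref{eq:sample} is then an arbitrarily small multiple of $\oR_n$.

Fix $\eps'>0$. Markov's inequality, Lemma~\ref{lem:elem}(b) and Eq.~\eqref{eq:Fbar} show that, for $m$ large enough, with probability at least $1-\alpha/2$ over the draws,
\begin{equation}\label{eq:Fhat}
F(\hat L)\le(1+\eps')F(\bar L)+\eps'\oR_n\le(1+3\eps')\,\oR_n/\eta\,.
\end{equation}

\emph{Step 3: from prediction to hidden information.} The conditional density $\hat k=k_*\hat L$ depends on $Z$ only through $O^\sT Z$. Let $\omega=(\psi,A,\Gamma)$ be the shadow associated with $O$. Set $\bar k=k_{\psi,\Gamma}(V|A\zeta)$ and $\ell=k_*/\bar k$. Let $\E_0$ refer to the law under which $V$ has density $\bar k$ given $Z$. Under this law $\Delta$ is independent of $(V,\zeta)$. By Jensen's inequality, $y\equiv\E_0[\ell^{1-b}|V,\zeta]\le1$. Young's inequality then gives
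\[
\E\hat L^b=\E_0\big[(\hat k/\bar k)^by\big]\le b\,\E_0[\hat k/\bar k]+(1-b)\E_0\,y^{1/(1-b)}\le b+(1-b)\E\,\ell^{-b}\,.
\]
By Lemma~\ref{lem:renyi} with $\rho=-b$ and Lemma~\ref{lem:dist}(c),
\[
F(\hat L)\ge(1-b)\big(\cI(\omega)-Cb\,\tr\Gamma\big)\ge(1-b)\big(\cI(\omega)-Cb\,(\cI(\omega)+\oR_n)\big)\,,
\]
where $C$ does not depend on $a$ or $\eta$. Combine this with Eq.~\eqref{eq:Fhat}, and take $a$, $\eps'$ and $1-\eta$ small in terms of $\eps$. \qed

\subsection{Proof of Proposition~\ref{pro:hide}}\label{proof:hide}

We may assume $\Gamma\ne0$. Let $\Gamma(t)$, $0\le t\le\tr\Gamma$, be the path from $0$ to $\Gamma$ that adds the eigencomponents of $\Gamma$ one after the other, with $\tr\Gamma(t)=t$. Let $\Delta(t)$ be a centered Gaussian process with independent increments and covariance $\Gamma(t)$, whose final value is $\Delta$. In model \eqref{eq:shadow}, define
\[
I(t)\equiv\E\log\frac{k_{\psi,\Gamma-\Gamma(t)}(V|A\zeta+\Delta(t))}{k_{\psi,\Gamma}(V|A\zeta)}\,.
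\]
Each increment of $I(t)$ is an information of the form treated in Lemma~\ref{lem:renyi}. Hence $I(t)$ is non-decreasing and Lipschitz, and goes from $0$ to $\cI(\omega)$.

Let $C_2$ be the constant of that lemma, and let $\rho>0$ be small. Cut the path into $s-3r$ pieces on which $I(t)+C_2\rho t$ has equal increments, and cut it also at its corners. We obtain $N\le s-2r$ pieces. On the $l$-th piece, $\Gamma(t)$ increases by a rank one matrix $b_lb_l^\sT$, and $I(t)$ increases by some $I_l$. Since $\tr\Gamma\le CR_n$ by Lemma~\ref{lem:dist}(c), we can fix $\rho=\rho(\eps)$ so that, for large $n$,
\begin{equation}\label{eq:piece}
I_l+C_2\rho\|b_l\|^2\le\frac{\cI(\omega)+C_2\rho\,\tr\Gamma}{s-3r}\le\Big(1-\frac\eps2\Big)\frac{\log p}n\,.
\end{equation}

Choose $N$ disjoint blocks in $\{2r+1,\dots,p\}$, of common size $q\ge p/(2s)$. Draw $J_l$ uniformly from block $l$, independently over $l$. Let the first $2r$ rows of $B$ be $A^\sT$, let row $J_l$ be $b_l^\sT$, and let the other rows vanish. Then $B$ has at most $s$ non-zero rows and $B^\sT B=\Lambda(\omega)$.

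We reveal the blocks one at a time. Let $\zeta_i$ be the first $2r$ coordinates of $Z_i$, and put
\[
U_{i,l}=A\zeta_i+\sum_{l'\le l}b_{l'}Z_{i,J_{l'}}\,,\qquad\Gamma_l=\sum_{l'>l}b_{l'}b_{l'}^\sT\,.
\]
Let $P_l$ be the law of the data when $Z_i\sim\normal(0,\id)$ and $V_i\sim k_{\psi,\Gamma_l}(\cdot|U_{i,l})$, averaged over the $J$'s. Then $P_0=\widetilde Q_\omega^{\otimes n}$, and $P_N$ is the mixture in the statement.

Condition on $J_1,\dots,J_{l-1}$. The density of $P_l$ with respect to $P_{l-1}$ is the average $\bar L$, over $j$ in block $l$, of
\[
L_j=\prod_{i\le n}\frac{k_{\psi,\Gamma_l}(V_i|U_{i,l-1}+b_lZ_{ij})}{k_{\psi,\Gamma_{l-1}}(V_i|U_{i,l-1})}\,.
\]
Under $P_{l-1}$, given $(V_i,U_{i,l-1})_{i\le n}$, these $q$ variables are i.i.d.\ with mean one. Lemma~\ref{lem:renyi} and Eq.~\eqref{eq:piece} give $\E L_j^{1+\rho}\le p^{\rho(1-\eps/2)}$. Truncate $L_j$ at $\lambda=p^{1-\eps/4}$. The truncated variables have conditional variance at most $\lambda$, so
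\[
\E|\bar L-1|\le2\,\E[L_j;\,L_j>\lambda]+\sqrt{\lambda/q}\le2p^{-\rho\eps/4}+\sqrt{2s}\,p^{-\eps/8}\,.
\]
This bounds the total variation between $P_l$ and $P_{l-1}$. Summing over $l\le s$ proves the claim with $\gamma=\rho\eps/20$. \qed

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:local} and Corollary~\ref{cor:ci}}\label{proof:main}

We first construct the test. For $\Psi\subset\reals^d$, write $\|\omega-\omega'\|=\|\psi-\psi'\|+\|A-A'\|+\|\Gamma-\Gamma'\|$.

\begin{lemma}\label{lem:test}
Fix $\eps\in(0,1)$, and let $D_n=D((1+\eps)\oR_n)$. Then $\Err_n\to0$ in each of these cases.
\begin{enumerate}
\item[(i)] In the general setting, if $\liminf D_n>0$.
\item[(ii)] In the regular setting, if $nD_n^2/\log n\to\infty$.
\item[(iii)] In the regular setting, if there are $\varrho_n\ge0$ with $nD_n^2/\log(2+\varrho_n/D_n)\to\infty$ and
\[
c\|\omega-\omega'\|-\varrho_n\le h(Q_\omega,Q_{\omega'})\le C\|\omega-\omega'\|\qquad\text{on }\cS(\Theta_0\cup\Theta_1,(1+\eps)\oR_n)\,.
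\]
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\alpha>0$. Set aside $n_2=\lceil\eps n/4\rceil$ observations, and run Table~\ref{tab:alg} on the others. By Proposition~\ref{pro:learn}, the shadow associated with $O$ has $\cI\le(1+\eps)\oR_n$ with probability at least $1-\alpha$. Condition on such an $O$. Constants below may depend on $m$.

The matrix $\Xi=O^\sT\Sigma O$ has spectrum in $[1/K,K]$. Let $Q_{\omega,\Xi}$ be the law of $(V,\Xi^{1/2}\zeta)$ when $(V,\zeta)\sim Q_\omega$. Under $\Theta_j$, the remaining pairs $(V_i,O^\sT Z_i)$ are i.i.d.\ from a member of the known family
\[
\cQ_j=\big\{Q_{\omega,\Xi}:\ \omega\in\cS(\Theta_j,(1+\eps)\oR_n),\ K^{-1}\id\preceq\Xi\preceq K\id\big\}\,.
\]
We have
\[
h(Q_{\omega',\Xi},Q_{\omega',\Xi'})\le C\|\Xi-\Xi'\|\le C'h(Q_{\omega,\Xi},Q_{\omega',\Xi'})\,.
\]
The first inequality follows from Lemma~\ref{lem:dist}(a) and the smoothness of $\Xi\mapsto\Xi^{-1/2}$ and of the Gaussian density. The second follows by comparing the Gaussian marginals. Since $h(Q_{\omega,\Xi},Q_{\omega',\Xi})=h(Q_\omega,Q_{\omega'})$, the triangle inequality gives
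\begin{equation}\label{eq:Xi}
\|\Xi-\Xi'\|+h(Q_\omega,Q_{\omega'})\le C\,h(Q_{\omega,\Xi},Q_{\omega',\Xi'})\,.
\end{equation}
So $\cQ_0$ and $\cQ_1$ are at distance at least $\delta=cD_n$.

We use Le Cam's theorem \cite[Chapter 16]{LC86}: two convex sets of distributions at Hellinger distance at least $\delta'$ can be tested from $n_2$ observations with both errors at most $e^{-n_2\delta'^2/2}$. Choose $(\delta/4)$-nets $\cN_j\subset\cQ_j$. For each pair $(P_0,P_1)\in\cN_0\times\cN_1$, apply the theorem to the Hellinger balls of radius $h(P_0,P_1)/4$ around $P_0$ and $P_1$, which are convex. Reject $\Theta_0$ if some $P_1$ wins against every $P_0$.

Under either hypothesis, an error requires that the net point closest to the truth lose one of its tests. Hence the error is at most
\[
\sum_{l\ge1}N_l\,e^{-n_2l^2\delta^2/8}\,,
\]
where $N_l$ bounds the number of net points in a ball of radius $(l+1)\delta$.

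By Lemma~\ref{lem:dist}(a), we can take $N_l$ bounded in case (i), and $N_l\le(C/\delta)^C$ in case (ii). In case (iii), take nets that are maximal $c\delta$-separated sets in the Euclidean parameter $(\omega,\Xi)$. Then Eq.~\eqref{eq:Xi} and a volume bound give $N_l\le(C(l+1+\varrho_n/\delta))^C$. In each case the sum tends to zero. Thus $\limsup\Err_n\le2\alpha$, and $\alpha$ is arbitrary.
\end{proof}

If $\log n=o(\log p)$, then $\oR_n=(1+o(1))R_n$. In general $\oR_n\le(1+C_1)R_n$. Cases (i) and (ii) therefore prove the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:local}.

For the lower bounds, choose $\omega_j\in\cS(\Theta_j,(1-\eps)R_n)$ with $n\,h(Q_{\omega_0},Q_{\omega_1})^2\to0$. In Theorem~\ref{thm:main} this is possible for small $\eps$, because $R>R_*$. By Proposition~\ref{pro:hide}, there are priors on the two hypotheses, with $\Sigma=\id$, whose mixtures are within total variation
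\[
8p^{-\gamma}+\sqrt n\,h(Q_{\omega_0},Q_{\omega_1})\to0\,.
\]
Hence $\Err_n\to1$. This proves both theorems.

We turn to Corollary~\ref{cor:ci}. If $w<W(R)$, there are two shadows in $\cS(\Theta,(1-\eps)R)$ with the same law and with values of $g$ more than $w$ apart. The corresponding mixtures are at total variation $o(1)$, and one interval of length $w$ cannot contain both values. So the two coverage probabilities sum to at most $1+o(1)$.

If $w>W(R)$, choose $R'>R$ and $w'$ with $W(R')<w'<w$. The set $\cS(\Theta,R')$ is compact, by Lemma~\ref{lem:dist}(a) and the lower semicontinuity of $\KL$. Therefore the hypotheses $\{g\le a\}$ and $\{g\ge a+w'\}$ have $D(R')>0$ for every $a$, and Theorem~\ref{thm:main} gives a consistent test between them. (If one of them is empty, use a constant test.) Run these tests for $a$ in a finite grid of spacing $w-w'$, extending from below $\min g-w'$ to above $\max g$. With probability tending to one, every rejection implies $g>a$ and every acceptance implies $g<a+w'$. If $a$ is the largest rejected grid point, then $g\in[a,a+w]$. \qed

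\subsection{Proof of Theorem~\ref{thm:heat}}\label{proof:heat}

Let $J(\psi,\Lambda)\equiv\E\int\nabla_uk\,\nabla_uk^\sT/k\,\de\nu$, evaluated at $u=G\sim\normal(0,\Lambda)$. By Assumption 3, this matrix is continuous in $(\psi,\Lambda)$. It is positive definite, because Assumption 2 bounds the Fisher information below for $\|u\|<1$.

\begin{lemma}\label{lem:lin}
Let Assumptions 1, 2 and 3 hold.
\begin{enumerate}
\item[(a)] For all shadows, $c\|\omega-\omega'\|-C\big(\cI(\omega)+\cI(\omega')\big)\le h(Q_\omega,Q_{\omega'})\le C\|\omega-\omega'\|$.
\item[(b)] Let $\omega_n\neq\omega_n'$ belong to $\cS(\Theta_+,o(1))$, with $h(Q_{\omega_n},Q_{\omega_n'})=o(\|\omega_n-\omega_n'\|)$. Along a subsequence, both converge to some $(\psi,A,0)$, and
\[
(\omega_n'-\omega_n)/\|\omega_n'-\omega_n\|\to(t,MA,H)\,,
\]
where $(t,M,H)$ is a non-zero solution of Eq.~\eqref{eq:heat} at $\psi$.
\item[(c)] If $\omega_n\to(\psi,A,0)$, then $\cI(\omega_n)=\frac12\<J(\psi,AA^\sT),\Gamma_n\>+o(\tr\Gamma_n)$.
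\end{enumerate}
\end{lemma}
\begin{proof}
Let $q=k_{\psi,\Gamma}(v|A\zeta)$. By the Gaussian interpolation formula, the derivative of $q$ along a segment with direction $(t,\dot A,H)$ is $\dot q=\E_\Delta\Phi$, where
\[
\Phi=\<t,\nabla_\psi k\>+\<\dot A\zeta,\nabla_uk\>+\tfrac12\<H,\nabla_u^2k\>\qquad\text{at }u=A\zeta+\Delta\,.
\]
By Cauchy--Schwarz, $\dot q^2/q\le\E_\Delta[\Phi^2/k]$. Integrate the derivative of $\sqrt q$ along the segment from $\omega$ to $\omega'=\omega+(t,\dot A,H)$. This gives
\begin{equation}\label{eq:path}
h(Q_\omega,Q_{\omega'})^2\le\frac14\sup\,\E_{\zeta,\Delta}\int\Phi^2/k\,\de\nu\,,
\end{equation}
where the supremum is over the segment. The upper bound in (a) follows. In particular, setting $\Gamma$ to zero moves $Q_\omega$ by at most $C\|\Gamma\|\le C\cI(\omega)$. For two shadows with $\Gamma=0$, the lower bound in (a) is Lemma~\ref{lem:dist}(b). The general case follows by the triangle inequality.

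For (b), part (a) shows that $\|\omega_n-\omega_n'\|\to0$. Pass to a subsequence on which $\omega_n\to(\psi,A,0)$ and the normalized differences converge to a unit vector $(t,\dot A,H)$. For each $(v,\zeta)$, the difference quotients of $q$ converge to $\Phi$ evaluated at $u=A\zeta$. Their $L^1$ norms tend to zero by hypothesis, so $\Phi=0$ almost everywhere by Fatou's lemma.

Since $A$ has rank $r$, we can write $\dot A=MA+A_\perp$ with $A_\perp A^\sT=0$. The vector $A_\perp\zeta$ is centered and independent of $A\zeta$. Averaging $\Phi=0$ given $A\zeta$ yields Eq.~\eqref{eq:heat}. It follows that $\<A_\perp\zeta,\nabla_uk\>=0$ almost everywhere. Then $\<J,A_\perp A_\perp^\sT\>=0$, and so $A_\perp=0$.

For (c), write $\Delta=\Gamma_n^{1/2}\xi$ with $\xi$ standard normal. The Gaussian logarithmic Sobolev inequality \cite{Gro75} states that $\E f\log f-\E f\log\E f\le\frac12\E[\|\nabla f\|^2/f]$. Apply it to $f(\xi)=k_{\psi_n}(v|A_n\zeta+\Gamma_n^{1/2}\xi)$ and integrate over $(v,\zeta)$. This gives $\cI(\omega_n)\le\frac12\<J(\psi_n,\Lambda(\omega_n)),\Gamma_n\>$, and the upper bound follows by continuity.

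For the lower bound, pass to a subsequence on which $(\Gamma_n/\tr\Gamma_n)^{1/2}\to S$. We have $\cI(\omega_n)=\E\int\{f\log(f/q)-f+q\}\de\nu$. The integrand is non-negative. After division by $\tr\Gamma_n$, it converges pointwise to $\<S\xi,\nabla_uk\>^2/(2k)$. Fatou's lemma concludes.
\end{proof}

\emph{Part (a) of the theorem.} Lemma~\ref{lem:lin}(a) gives $D_n\ge c\mu_n-CR_n\ge c\mu_n/2$. Apply Lemma~\ref{lem:test}(iii) with $\varrho_n=CR_n$.

\emph{Part (b).} There is $c_0>0$ such that $h(Q_\omega,Q_{\omega'})\ge c_0\|\omega-\omega'\|$ on $\cS(\Theta_+,c_0)$. Otherwise Lemma~\ref{lem:lin}(b) would produce a non-zero solution. If $R_n$ is below a small constant, Lemma~\ref{lem:test}(iii) thus applies with $\eps=1/2$, $\varrho_n=0$ and $D_n\ge c_0\mu_n$.

\emph{Part (c).} Scale the solution so that $t_1=1$, and write $H=H_+-H_-$ with $H_\pm\succeq0$. Take $A$ with $AA^\sT=\id$, let $\mu=C/\sqrt n$, and set
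\[
\omega_0=(\psi,A,\mu H_-)\,,\qquad\omega_1=(\psi+\mu t,\,A+\mu MA,\,\mu H_+)\,.
\]
For large $n$ these are shadows of the null and of the alternative, and $\cI(\omega_j)=O(\mu)\le R_n/2$ by Lemma~\ref{lem:renyi}. Apply Eq.~\eqref{eq:path} with direction $\mu(t,MA,H)$. At the limit point $(\psi,A,0)$, the function $\Phi/\mu$ vanishes by Eq.~\eqref{eq:heat}. By Assumption 3 and dominated convergence, $h(Q_{\omega_0},Q_{\omega_1})=o(\mu)$. Theorem~\ref{thm:local}(b) with $\eps=1/2$ now gives $\Err_n(\mu)\to1$. As this holds for every $C$, it also holds along some $C=C_n\to\infty$. \qed

\subsection{Proofs of Theorem~\ref{thm:glm} and Corollary~\ref{cor:glm}}

The assumptions are verified in Appendix~\ref{app:glm}. Write $\chi=Y-\varphi'(\vartheta)$. In model \eqref{eq:gauss}, let $e=T-u_1$. At $\beta=0$ we have $J={\rm diag}(\tau^{-2},J_2)$, with $J_2=\E\varphi''(G_2)$ and $\tau^2J_2\ge\kappa$. Note that $\mu_n^*=2R_n/\sqrt\kappa$.

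\emph{Lower bound.} Let $\mu=(1-\eps)\mu_n^*$. Choose $\tau=\tau_0$ and $AA^\sT=\lambda\id$, with $\lambda\in(1/K,K)$ such that $\tau\sqrt{J_2}\le(1+\eps/2)\sqrt\kappa$. Put $a_1^2=\mu\tau^3\sqrt{J_2}/2$ and $a_2^2=\mu\tau/(2\sqrt{J_2})$, so that $2a_1a_2=\mu\tau^2$. Consider the two shadows
\[
\beta=0,\quad\Gamma=\begin{pmatrix}a_1^2&a_1a_2\\a_1a_2&a_2^2+\mu^2\tau^2\end{pmatrix};\qquad\qquad\beta=\mu,\quad\Gamma=\begin{pmatrix}a_1^2&-a_1a_2\\-a_1a_2&a_2^2\end{pmatrix}.
\]
Given $\zeta$, the pair $(T,\vartheta)$ is Gaussian with mean $A\zeta$ and covariance $\tau^2(1,\beta)^\sT(1,\beta)+\Gamma$. This matrix is the same for both shadows, so their laws coincide. By Lemma~\ref{lem:lin}(c), both have
\[
\cI=(1+o(1))\,\mu\tau\sqrt{J_2}/2\le(1-\eps/3)R_n\,.
\]
Theorem~\ref{thm:local}(b) applies.

\emph{Upper bound.} Let $\mu=(1+\eps)\mu_n^*$. We claim that $D((1+\eps/2)R_n)\ge cR_n$ for large $n$. Since $nR_n^2\to\infty$, Lemma~\ref{lem:test}(iii) with $\varrho_n=CR_n$ then finishes the proof.

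If the claim fails, there are along a subsequence null and alternative shadows $\omega_n,\omega_n'$, with $\cI\le(1+\eps/2)R_n$ and Hellinger distance $o(R_n)$. By Lemma~\ref{lem:lin}(a), $\|\omega_n-\omega_n'\|$ is of exact order $R_n$. Lemma~\ref{lem:lin}(b) gives a solution $(t,M,H)$ at a point $(0,\tau)$.

At this point $e$ and $Y$ are independent given $u$. Divided by $k$, the left side of Eq.~\eqref{eq:heat} equals $(t_1+H_{12}/\tau^2)\,e\chi$, plus a function of $(e,u)$, plus a function of $(Y,u)$. Multiplying by $e\chi$ and taking expectations given $u$, we find $t_1=-H_{12}/\tau^2$. Therefore
\[
|\beta_n'|\le\big(|\Gamma_{n,12}|+|\Gamma_{n,12}'|\big)/\tau^2+o(R_n)\,.
\]
By Lemma~\ref{lem:lin}(c), each of the two shadows satisfies
\[
\cI\ge\tfrac12\big(\Gamma_{11}/\tau^2+J_2\Gamma_{22}\big)-o(R_n)\ge|\Gamma_{12}|\sqrt{J_2}/\tau-o(R_n)\,.
\]
Hence $|\beta_n'|\le(1+\eps/2+o(1))\,2R_n/\sqrt\kappa$, which contradicts $|\beta_n'|\ge\mu$. This proves Theorem~\ref{thm:glm}.

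\emph{The corollary.} In model \eqref{eq:gauss}, direct differentiation gives
\[
\partial_\beta k=\tau^2\big(\partial_{u_1}\partial_{u_2}k+\beta\,\partial_{u_2}^2k\big)\,.
\]
So parts (a) and (c) of Theorem~\ref{thm:heat} apply. In model \eqref{eq:binary}, let $e=T-\pi(u_1)$. Divided by $k$, Eq.~\eqref{eq:heat} reads
\[
e\Big\{(Mu)_1+\tfrac12H_{11}(1-2\pi(u_1))\Big\}+\chi\big\{tT+(Mu)_2+H_{12}e\big\}+\tfrac12H_{22}\big(\chi^2-\varphi''(\vartheta)\big)=0\,.
\]
Averaging over $Y$ shows that the first bracket vanishes. Since $\pi$ is not affine, $M_{11}=M_{12}=H_{11}=0$. Now set $T=0$. The remaining terms depend on $u_1$ only through $M_{21}u_1-H_{12}\pi(u_1)$, so $M_{21}=H_{12}=0$. We are left with
\[
M_{22}u_2\chi+\tfrac12H_{22}\big(\chi^2-\varphi''(u_2)\big)=0\,.
\]
For a linear outcome this is a polynomial identity in $\chi$. For a logistic outcome, $\chi^2-\varphi''(u_2)=(1-2\pi(u_2))\chi$. In both cases $M_{22}=H_{22}=0$. Finally, $T=1$ gives $t=0$, and Theorem~\ref{thm:heat}(b) applies. \qed

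\appendix
\section{Auxiliary lemmas}\label{app:aux}

\begin{lemma}\label{lem:dist}
Let $(G,G')$ be a centered Gaussian vector in $\reals^{2r}$, with covariance bounded by a constant. Put ${\sf d}^2=\dist(\psi,\psi')^2+\E\|G-G'\|^2$ and ${\sf h}^2=\E\,h(k_\psi(\cdot|G),k_{\psi'}(\cdot|G'))^2$. Let $\omega,\omega'$ be shadows.
\begin{enumerate}
\item[(a)] Under Assumption 1, ${\sf h}\le C{\sf d}$ and
\[
h\big(k_{\psi,\Gamma}(\cdot|u),k_{\psi',\Gamma'}(\cdot|u')\big)\le C\big(\dist(\psi,\psi')+\|u-u'\|+\|\Gamma^{1/2}-\Gamma'^{1/2}\|\big)\,.
\]
In particular, $Q_\omega$ is Lipschitz in $(\psi,A,\Gamma^{1/2})$.
\item[(b)] In the regular setting, ${\sf d}\le C{\sf h}$ and $\tr\Gamma\le C\cI(\omega)$.
\item[(c)] In either setting, ${\sf d}^2\le C({\sf h}^2+R_n)$ and $\tr\Gamma\le C(\cI(\omega)+R_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assumption 1 and Jensen's inequality give $h(k_x,k_{x'})^2\le\KL(k_x\|k_{x'})\le C_0|x-x'|^2/\rho_0$. Part (a) follows by the joint convexity of $h^2$.

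For (b), write $(G,G')=S\xi$, with $\xi$ standard normal and $S$ bounded. On an event ${\cal A}=\{\|\xi\|\le c\}$ we have $\|G\|,\|G'\|\le1$. Also $\E[\xi\xi^\sT;{\cal A}]$ is a positive multiple of the identity. So Assumption 2 gives ${\sf h}^2\ge c{\sf d}^2$. Now take $G=A\zeta+\Delta$ and $G'=A\zeta+\Delta'$, with $\Delta'$ an independent copy of $\Delta$. Then
\[
\cI(\omega)\ge\E\,h\big(k_\psi(\cdot|G),k_{\psi,\Gamma}(\cdot|A\zeta)\big)^2\ge{\sf h}^2/4\ge c\,\tr\Gamma\,.
\]
Part (c) follows from (b) in the regular setting. In the general setting it holds because ${\sf d}$ and $\Gamma$ are bounded and $R_n$ is bounded below.
\end{proof}

\begin{lemma}\label{lem:renyi}
Under Assumption 1, there are $\rho_1,C_2>0$ with the following property. Let $\Gamma_0\succeq0$ and $0\preceq\Gamma\preceq K\id$. Let $U$ be any random vector, let $\Delta\sim\normal(0,\Gamma)$ be independent of $U$, and let $V\sim k_{\psi,\Gamma_0}(\cdot|U+\Delta)$. Define
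\[
\ell=\frac{k_{\psi,\Gamma_0}(V|U+\Delta)}{k_{\psi,\Gamma_0+\Gamma}(V|U)}\,,\qquad I=\E\log\ell\,.
\]
Then $0\le I\le C_2\tr\Gamma$, and $\E\,\ell^\rho\le1+\rho I+C_2\rho^2\tr\Gamma$ for $|\rho|\le\rho_1$.
\end{lemma}
\begin{proof}
Take $\rho_2=2\rho_1\le\rho_0$ so small that $8KC_0\rho_2\le\rho_0$. By Jensen's inequality, Assumption 1 holds with exponent $\rho_2$ and constant $C_0\rho_2/\rho_0$. The function $(x,y)\mapsto x^{1+\rho_2}y^{-\rho_2}$ is jointly convex. Hence, with $\Delta'$ an independent copy of $\Delta$,
\[
\E\,\ell^{\rho_2}\le\E\exp\big(C_0\rho_2\|\Delta-\Delta'\|^2/\rho_0\big)\le1+C\tr\Gamma\,.
\]
The information $I$ is non-negative, and $I\le\rho_2^{-1}\log\E\,\ell^{\rho_2}\le C\tr\Gamma$.

Let $\E_0$ refer to the law under which $V\sim k_{\psi,\Gamma_0+\Gamma}(\cdot|U)$, independently of $\Delta$. Then $\E[\,\cdot\,]=\E_0[\ell\,\cdot\,]$ and $\E_0\,g_{\rho_2}(\ell)=\E\,\ell^{\rho_2}-1$. For $|\rho|\le\rho_1$ and $x>0$,
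\[
x(x^\rho-1-\rho\log x)\le\tfrac12\rho^2\,x(\log x)^2\max(x^{\rho_1},x^{-\rho_1})\le C\rho^2g_{\rho_2}(x)\,.
\]
The last step holds because the ratio of the two sides stays bounded as $x\to0,1,\infty$. Put $x=\ell$ and apply $\E_0$.
\end{proof}

\begin{lemma}\label{lem:elem}
(a) Let $\hat x$ be the average of $m$ independent copies of a random variable $x>0$ with finite mean $\bar x$. For $\lambda\ge1$,
\[
\E\big(\sqrt{\hat x}-\sqrt{\bar x}\big)^2\le\frac{16\lambda}m\,\E(\sqrt x-1)^2+2\,\E(x-\lambda)_+\,.
\]
(b) For $b\in(0,1)$ and $\eps>0$, there is $C$ such that $f_b(y)\le(1+\eps)f_b(x)+C(\sqrt x-\sqrt y)^2$ for all $x,y\ge0$.
\end{lemma}
\begin{proof}
(a) Split $x$ into $y=\min(x,\lambda)$ and $(x-\lambda)_+$. The function $(a,a')\mapsto(\sqrt a-\sqrt{a'})^2$ is subadditive, so we can treat the two parts separately. The second contributes at most $2\E(x-\lambda)_+$. The first contributes at most ${\rm Var}(y)/(m\E y)$.

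If $\E y\ge1/4$, use ${\rm Var}(y)\le\E(y-1)^2\le4\lambda\E(\sqrt y-1)^2$. If $\E y<1/4$, use ${\rm Var}(y)/\E y\le\lambda$ and $\E(\sqrt y-1)^2\ge1/4$. In both cases, conclude by $(\sqrt y-1)^2\le(\sqrt x-1)^2$.

(b) Write $f_b(w^2)=(w-1)^2G_b(w)$. The function $G_b$ extends to a positive continuous function on the compact set $[0,\infty]$. Let $w=\sqrt x$ and $w'=\sqrt y$. If $|w'-w|\le\delta|w-1|$ for a small $\delta=\delta(b,\eps)$, uniform continuity gives $f_b(y)\le(1+\eps)f_b(x)$. Otherwise $f_b(y)\le(\max G_b)(1+1/\delta)^2(w'-w)^2$.
\end{proof}

\section{Verification of the assumptions for generalized linear models}\label{app:glm}

Let $C_\varphi=\sup\varphi''$. We have
\[
\int\frac{f(y|\vartheta)^2}{f(y|\vartheta')}=e^{\varphi(2\vartheta-\vartheta')-2\varphi(\vartheta)+\varphi(\vartheta')}\le e^{C_\varphi(\vartheta-\vartheta')^2}\,.
\]
Applied to $Y$ and then to $T$, this gives Assumption 1 for model \eqref{eq:binary}.

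For model \eqref{eq:gauss}, let $\ell_T$ be the likelihood ratio of $T$ under $x$ and $x'$. Jensen's and Cauchy--Schwarz inequalities give, for $\rho\le1$,
\[
\int k_x^{1+\rho}k_{x'}^{-\rho}\de\nu\le\big(\E_x\ell_T^{2\rho}\big)^{1/2}\big(\E_x\,e^{2\rho C_\varphi(\vartheta-\vartheta')^2}\big)^{1/2}\,.
\]
Here $|\vartheta-\vartheta'|\le|\beta-\beta'||e|+2\|u-u'\|$, with $e\sim\normal(0,\tau^2)$. For small $\rho$, both factors are Gaussian integrals bounded by $\exp(C|x-x'|^2)$. This is Assumption 1.

In both models, each derivative of $k$ in Assumption 3 is $k$ times a polynomial in $e$, $\chi$ and $\varphi''(\vartheta)$, with bounded continuous coefficients and degree at most two in $\chi$. The fourth moment of $\chi$ given $T$ is $\varphi''''+3\varphi''^2$, which is bounded. So the $L^2$ norms are bounded and continuous. Pointwise continuity and continuity of the norm imply continuity in $L^2$. The growth condition holds because $\varphi$ is convex and $\varphi'$ is Lipschitz.

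Finally, $x\mapsto k_x$ is one-to-one. The law of $T$ determines $u_1$, and also $\tau$ in model \eqref{eq:gauss}. The law of $Y$ given $T$ then determines $\beta$ and $u_2$. The scores span $\{e,\,e^2-\tau^2,\,\chi,\,e\chi\}$ in the first model and $\{e,\,\chi,\,T\chi\}$ in the second, so the Fisher information is non-singular. Compactness of $\Psi\times\{\|u\|\le1\}$ gives Assumption 2.

\end{document}
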